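\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\mathbb Z}} \def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\Q{{\mathbb Q}}
\def\Gm{{\mathbb G}_m}
\def\cZ{{\mathcal Z}} \def\cH{{\mathcal H}} \def\cW{{\mathcal W}}
\def\cO{{\mathcal O}} \def\cF{{\mathcal F}}
\def\upi{\underline\pi}
\def\t{\widetilde}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\ev}{ev}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
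\newtheorem{Problem}[Theorem]{Problem}

\begin{document}

\title{\Large Canonical immersions of manifolds in Euclidean space.\\ The immersion conjecture for pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed connected smooth $n$-manifold, $\alpha(n)$ the number of ones in the binary expansion of $n$, and $m(n):=2n-\alpha(n)$.
We construct {\it a regular homotopy class of immersions $M\to\R^{m(n+1)}$ which is natural for all embeddings of manifolds}, in particular for all diffeomorphisms.
For $n\ge4$ this class contains an immersion into $\R^{m(n)}$.
Previously only the existence of some immersion into $\R^{m(n)}$ was known, by R.~Cohen's 1985 solution of the immersion conjecture.

We also prove the immersion conjecture for pairs: if $N\subset M$ is a closed submanifold of dimension $j\ge4$, then some immersion $M\to\R^{m(n)}$ takes $N$ into $\R^{m(j)}$.

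We use neither Cohen's theorem nor Brown--Gitler spectra, so we obtain a new proof of the immersion conjecture itself.
We approximate $M$ by real algebraic varieties and deduce the vanishing of all obstructions from the theory around the Milnor conjecture.
\end{abstract}

\tableofcontents

\section{Overview and main results}\label{s:intro}

Manifolds are smooth, closed, connected and of positive dimension.
Denote by $\Imm^m(M)$ the set of regular homotopy classes of immersions $M\to\R^m$.
We use the standard inclusions $\R^m\subset\R^{m+1}$ and give a class and its image the same name.
Let $\alpha(n)$ be the number of ones in the binary expansion of $n$, and put
$$m(n):=2n-\alpha(n).$$
This function is strictly increasing.

\begin{Remark}[Earlier work]\label{r:earlier}
The immersion conjecture says that for $n>1$ every $n$-manifold immerses in $\R^{m(n)}$.
It arose from Massey's theorem that the normal Stiefel--Whitney classes vanish above degree $n-\alpha(n)$ \cite{Ma60}.
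R.~Brown proved it up to cobordism \cite{Br71}.
R.~Cohen proved it in full \cite{Co85}, completing a program of E.~Brown and Peterson \cite{BP79} based on Brown--Gitler spectra.

Cohen's theorem asserts existence for one manifold at a time.
In this range of dimensions immersions are classified by homotopy theory \cite{Hi59, HH62}.
The classification uses {\it relative} invariants, which compare an immersion with an arbitrarily chosen one.
(The same happens for embeddings; see the remark after Theorem 1.6 of \cite{CS16}.)
So one asks whether there is a preferred immersion, and whether an immersion can be optimal on a manifold and on its submanifolds at the same time.
\end{Remark}

Our two main results answer these questions.

\begin{Theorem}\label{t:can}
One can assign to every $n$-manifold $M$ a class $c(M)\in\Imm^{m(n+1)}(M)$ so that

(a) for every embedding $e\colon N\to M$ we have $c(M)\circ e=c(N)$ in $\Imm^{m(n+1)}(N)$; in particular, $c(M)$ is fixed by all diffeomorphisms of $M$;

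(b) for $n\ge4$ the class $c(M)$ contains an immersion with image in $\R^{m(n)}$.
\end{Theorem}

\begin{Theorem}\label{t:rel}
Let $M$ be an $n$-manifold, $n\ge4$, and $N_1,\ldots,N_r\subset M$ submanifolds of positive codimension, $r\ge0$. They may intersect arbitrarily.
Then there is an immersion $g\colon M\to\R^{m(n)}$ representing $c(M)$ such that
$$[g|_{N_i}]=c(N_i)\quad\text{in}\quad\Imm^{m(n)}(N_i)\quad\text{for every}\quad i=1,\ldots,r.$$
\end{Theorem}

\begin{Corollary}[The immersion conjecture for pairs]\label{c:pair}
Let $N$ be a $j$-dimensional submanifold of an $n$-manifold $M$, where $4\le j<n$.
Then there is an immersion $g\colon M\to\R^{m(n)}$ such that $g(N)\subset\R^{m(j)}$.
\end{Corollary}

\begin{Corollary}\label{c:group}
For $m\ge m(n+1)$ the set $\Imm^m(M)$ has a structure of an abelian group with zero $c(M)$.
The maps induced by diffeomorphisms, by restrictions to submanifolds and by the inclusion $\R^m\subset\R^{m+1}$ are homomorphisms.
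\end{Corollary}

All four statements are proved in \S\ref{s:main}.

\begin{Example}\label{e:sharp}
(a) Let $\Pi_n$ be the product of the spaces $\R P^{2^b}$ over the terms $2^b$ of the binary expansion of $n$.
Its normal Stiefel--Whitney class of degree $n-\alpha(n)$ is non-zero.
So for the pair $\Pi_j\subset\Pi_n\#(\Pi_j\times S^{n-j})$ neither dimension in Corollary \ref{c:pair} can be lowered.

(b) A diffeomorphism-invariant class need not exist in $\R^{m(n)}$.
Classes of immersions of the orientable surface of genus 2 in $\R^3$ correspond to spin structures, and no spin structure is fixed by all diffeomorphisms.
\end{Example}

The existence of an immersion $M\to\R^{m(n)}$ is Cohen's theorem, and is not new.
As far as we know, the class $c(M)$, Theorem \ref{t:rel} for $r>0$ and the corollaries are new.
Our proof is independent of \cite{BP79, Co85}.

The main step is the Vanishing Theorem \ref{t:van}, a statement in motivic homotopy theory over $\R$.
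Its proof uses known results of Voevodsky, Orlov--Vishik--Voevodsky, Kahn--Sujatha, Vishik and Hopkins--Morel--Hoyois, which we state in \S\ref{s:psi} and \S\ref{s:mod}.
We pass from manifolds to varieties using a comparison theorem of Benoist \cite{Be24}.
A related connection, at the level of cohomology, was found by Benoist and Wittenberg, who carried the Brown--Peterson relations over to real varieties without real points \cite{BW24}.
The idea of our proof is explained in Remark \ref{r:idea}.

\section{Definition of the class $c(M)$}\label{s:def}

We use the following conventions.

$\bullet$ Categories of spectra are $\infty$-categories. Null-homotopies of a given map are considered up to homotopy. `$r$-connective' means that the homotopy vanishes in degrees $<r$, and `$j$-truncated' that it vanishes in degrees $>j$.

$\bullet$ $G=\Z_2$, $\sigma$ is the sign representation, and $\C=\R\oplus\sigma$.

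$\bullet$ For a genuine $G$-spectrum $X$ we denote by $\Phi X$ the geometric fixed points and by $X_h$ the homotopy orbits. There is a natural fibre sequence
$$(S^{k\sigma}\wedge X)^G\to\Phi X\xrightarrow{~\partial_k~}\Sigma(S^{k\sigma}\wedge X)_h.$$

$\bullet$ A {\it Borel spectrum} $P$ is a spectrum with a $G$-action. We regard it as a cofree genuine $G$-spectrum, so that $\Phi P$ is the Tate construction. Connectivity and Postnikov truncations of a $G$-spectrum are those of the underlying Borel spectrum.

$\bullet$ A Borel spectrum is {\it 2-finite} if the sum of its homotopy groups is a finite 2-group. If it is also $j$-truncated, then it is a finite extension of spectra $\Sigma^iH\Z_2$ with $i\le j$.

\smallskip
{\bf Definition of $Z_M$, $[M]$, $e^!$ and $I_k(M)$.}
Let $Z_M:=M^{(n-TM)\otimes\C}$ be the Thom $G$-spectrum, where $G$ acts trivially on $M$.
Let $[M]\colon S^n\to\Phi Z_M=M^{n-TM}$ be the Pontryagin--Thom map.
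By Atiyah duality $S^{-n\C}\wedge Z_M$ is dual to $M^{TM\otimes\sigma}$.
So the differential of an embedding $e\colon N\to M$ of codimension $p$ induces a map
$$e^!\colon Z_M\to S^{p\C}\wedge Z_N,$$
which carries $[M]$ to $\Sigma^p[N]$.
Denote by $I_k(M)$ the set of null-homotopies of $\partial_k\circ[M]$.

\begin{Lemma}[proved in \S\ref{s:top}]\label{l:imm}
(a) For $k\ge2$ there is a map $\Imm^{n+k}(M)\to I_k(M)$.
It is surjective for $2k\ge n+1$ and bijective for $2k\ge n+2$.
It commutes with increasing $k$, and it takes restriction along $e$ to the map $I_k(M)\to I_{k+p}(N)$ induced by $e^!$.

(b) Let $Z_M\to P$ be a map to a Borel spectrum with $r$-connective fibre, and $s$ a null-homotopy of $[M]$ in $\Phi P$.
If $k+r\ge n$, then $\partial_ks$ is the image of an element of $I_k(M)$.
If $k+r>n$, then this element is unique.
\end{Lemma}

Let $SH$ be the category of motivic spectra over $\R$.
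Put $T:=\Sigma\Gm$ and $E\{w\}:=\Gm^{\wedge w}\wedge E$.
We use the homotopy $t$-structure on $SH$ \cite{Mo04}, \cite[\S2]{Ho15}.
Its connective part is generated under colimits and extensions by the spectra $Y_+\{w\}$, where $Y$ is a smooth variety and $w\in\Z$.
Objects of the heart are called {\it homotopy modules}, and $\upi_qE$ denotes the $q$-th homotopy module of $E$.
A {\it Thom object} is the Thom spectrum $Y^V$ of a virtual vector bundle $V$ on a smooth variety $Y$.
It is connective if $V$ has rank 0.

The equivariant Betti realization $\Real$ sends $Y$ to $Y(\C)$, $\Gm$ to $S^\sigma$ and $T$ to $S^\C$ \cite{HO16}.
It is symmetric monoidal and has a right adjoint $\Sing$.
For $E\in SH$ and a Borel spectrum $P$ put
$$\Phi E:=\Phi\Real E\quad\text{and}\quad\t P:=\tau_{\ge0}\Sing P.$$
Thus $\Phi(Y_+)=Y(\R)_+$, and the counit gives a map $\Phi\t P\to\Phi P$.

\smallskip
{\bf Definition of a model.}
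Choose a real analytic structure on $M$.
A {\it model} of $M$ consists of a smooth affine $\R$-variety $Y$, an analytic map $\varphi\colon M\to Y(\R)$, a vector bundle $V$ of rank $n$ on $Y$ and an analytic isomorphism $\varphi^*V(\R)\cong TM$.
We denote a model by its connective Thom object $\cZ=Y^{n-V}$.
It comes with a map $Z_M\to\Real\cZ$.

\begin{Lemma}[proved in \S\ref{s:top}]\label{l:model}
(a) The models of $M$ form a cofiltered category. For every 2-finite $P$ the map
$\colim_{\cZ}\Map(\cZ,\Sing P)\to\Map(Z_M,P)$
is an equivalence.

(b) Let $e\colon N\to M$ be an analytic embedding of codimension $p$, and $\cZ_N$ a model of $N$.
Then there are a model $\cZ$ of $M$ and a map $\cZ\to T^p\wedge\cZ_N$ whose realization, restricted to $Z_M$, is homotopic to
$$Z_M\xrightarrow{~e^!~}S^{p\C}\wedge Z_N\to S^{p\C}\wedge\Real\cZ_N.$$
\end{Lemma}

Denote by $H\in SH$ the spectrum of mod 2 motivic cohomology.
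Put $\alpha(n):=\infty$ for $n<0$.

\begin{Lemma}[proved in \S\ref{s:psi}]\label{l:psi}
There are homological functors $\Psi_n$ on $SH$, $n\in\Z$, which preserve sums, and natural maps $\Psi_nE\to\pi_n\Phi E$, with the following properties.

(a) The natural map is an isomorphism if $E=\Sigma^{-s}Y^V$ and $s\ge0$. We have $\Psi_{n+1}(T\wedge E)=\Psi_nE$, compatibly with the natural maps.

(b) $\Psi_nE=0$ if $E$ is $(n+1)$-connective.

(c) $\Psi_n(Q_+\wedge E)=0$ for every $E$ if $Q$ is smooth and projective and $Q(\R)=\emptyset$.

(d) $\Psi_n(H\{w\})=0$ if $w<\alpha(n)$.
\end{Lemma}

\begin{Lemma}[proved in \S\ref{s:mod}]\label{l:mod}
There are classes $\cH_h$ of homotopy modules, $h\in\Z$, with the following properties.

(a) $\cH_h$ is closed under extensions, and $\cH_h\subset\cH_{h+1}=\cH_h\{1\}$.

(b) A map from an object of $\cH_h$ to an object of $\cH_{h'}$ has kernel in $\cH_h$ and cokernel in $\cH_{h'}$.

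(c) $\Psi_nJ=0$ if $J\in\cH_h$ and $h<\alpha(n)$.

(d) If $P$ is 2-finite and $j$-truncated, then $\upi_q\Sing P\in\cH_{j-q}$ for every $q\in\Z$.
\end{Lemma}

Denote $d(n):=\alpha(n+1)-2$. Then $d(n)<\alpha(n)$.

\begin{Theorem}[Vanishing]\label{t:van}
(a) If $E\in SH$ is connective and $\upi_qE\in\cH_{\alpha(n-q)+q-1}$ for $0\le q\le n$, then $\Psi_nE=0$.

(b) Let $P$ be 2-finite and $j$-truncated. If $j<\alpha(n)$, then $\Psi_n\t P=0$. If $j\le d(n)$, then also $\Psi_n\Sigma^{-1}\t P=0$.
\end{Theorem}

\begin{proof}
(a) By Lemma \ref{l:psi}.b it suffices to consider the Postnikov layers in degrees $0\le q\le n$.
For these, Lemmas \ref{l:psi}.a and \ref{l:mod}.ac give
$$\Psi_n(\Sigma^q\upi_qE)=\Psi_{n-q}\bigl((\upi_qE)\{-q\}\bigr)=0.$$

(b) The first assertion follows from (a), Lemma \ref{l:mod}.d and the inequality $\alpha(n)\le\alpha(n-q)+q$.
The second follows in the same way, because $\Psi_n\Sigma^{-1}\t P=\Psi_{n+1}(\t P\{1\})$.
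\end{proof}

{\bf Definition of a standard null-homotopy.}
Let $\cZ$ be a Thom object, and $f\colon S^n\to\Phi\cZ$ and $\gamma\colon\cZ\to E$ maps.
A null-homotopy of $f$ in $\Phi E$ defines an element of $\pi_n\Phi\fib\gamma$.
We call the null-homotopy {\it standard} if this element comes from $\Psi_n\fib\gamma$.

Standard null-homotopies are preserved by smashing with $T^{\pm1}$.
They are also preserved by pushing forward along a commutative square from $\gamma$ to another map $\gamma'\colon\cZ'\to E'$.

\begin{Lemma}\label{l:std}
If $\Psi_nE=0$, then a standard null-homotopy exists.
If $\Psi_n\Sigma^{-1}E=0$, then there is at most one.
\end{Lemma}

\begin{proof}
We have an exact sequence
$$\Psi_n\Sigma^{-1}E\to\Psi_n\fib\gamma\to\Psi_n\cZ=\pi_n\Phi\cZ\to\Psi_nE.$$
This gives existence.
If the first group is zero, then two standard null-homotopies define the same element of $\pi_n\Phi\fib\gamma$.
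So their difference in $\pi_{n+1}\Phi E$ comes from $\pi_{n+1}\Phi\cZ=\Psi_n\Sigma^{-1}\cZ$.
Hence it comes from $\Psi_n\Sigma^{-1}E=0$.
\end{proof}

{\bf Definition of $s(u)$.}
Let $P$ be 2-finite and $d(n)$-truncated, and $u\colon Z_M\to P$ a map.
Models are connective. So by Lemma \ref{l:model}.a there are a model $\cZ$, a map $\gamma\colon\cZ\to\t P$ and a homotopy from the induced map $Z_M\to P$ to $u$.
By Theorem \ref{t:van}.b and Lemma \ref{l:std}, $[M]$ has a unique standard null-homotopy in $\Phi\t P$.
Let $s(u)$ be its image in $\Phi P$.

By Lemma \ref{l:model}.a any two choices of the data become equivalent on a finer model.
The standard null-homotopy for the finer model is standard for both of the original ones.
Hence $s(u)$ is well-defined. It is natural for maps $P\to P'$ of 2-finite $d(n)$-truncated spectra.

\begin{Remark}[Passing to the limit]\label{r:lim}
Let $P$ be a Borel spectrum the sum of whose homotopy groups is finitely generated.
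Let $(P_l)$ be a tower of 2-finite spectra under $P$, with homotopy in a fixed finite range of degrees, whose limit is the 2-completion of $P$.
Then $\Phi P=\lim\Phi P_l$.
Indeed, Tate cohomology of $G$ with finitely generated coefficients is unchanged by 2-completion, and homotopy orbits commute with this limit because $BG$ has finite skeleta.
The groups $\pi_i\Phi P_l$ are finite.
So a null-homotopy of a map $S^n\to\Phi P$ is the same as a compatible sequence of null-homotopies in the $\Phi P_l$, and for each $l$ there are finitely many of those.
\end{Remark}

{\bf Definition of $X_M$, $s_M$ and $c(M)$.}
Put
$$X_M:=\tau_{\le d(n)}Z_M\quad\text{and}\quad X_{M,l}:=\tau_{\le d(n)}(Z_M/2^l).$$
By Remark \ref{r:lim} the null-homotopies $s_{M,l}:=s(Z_M\to X_{M,l})$ define a null-homotopy $s_M$ of $[M]$ in $\Phi X_M$.
Take $k=m(n+1)-n=n-d(n)$.
The fibre of $Z_M\to X_M$ is $(d(n)+1)$-connective.
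So by Lemma \ref{l:imm}.b $s_M$ determines a unique element of $I_k(M)$.
Since $n+1\ge2\alpha(n+1)-1$, we have $2k\ge n+2$.
Define $c(M)\in\Imm^{m(n+1)}(M)$ to be the class corresponding to this element by Lemma \ref{l:imm}.a.

The construction depends only on the analytic manifold $M$.
Every diffeomorphism between closed analytic manifolds is isotopic to an analytic one.
Hence $c(M)$ is independent of the analytic structure and is natural for diffeomorphisms.

\section{Proof of Theorems \ref{t:can}, \ref{t:rel} and their corollaries}\label{s:main}

\begin{proof}[Proof of Theorem \ref{t:rel}]
The statement is unchanged if each $N_i$ is moved by its own isotopy. So assume that the $N_i$ are analytic.
Denote by $n_i$ and $p_i$ the dimension and the codimension of $N_i$, and put $a:=\alpha(n)$.
Using the maps $e^!$ define Borel spectra
$$B:=\bigvee_iS^{p_i\C}\wedge X_{N_i},\quad F:=\fib(Z_M\to B),\quad A:=\cof(\tau_{\ge a}F\to Z_M).$$
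The map $Z_M\to A$ has $a$-connective fibre.
The map $A\to B$ has fibre $\tau_{<a}F$.
Since $d(n)<a$, the map $Z_M\to X_M$ factors through $A$.
Define $B_l,F_l,A_l$ in the same way from $Z_M/2^l$ and the $X_{N_i,l}$.
All their homotopy groups are finite, so the limit over $l$ commutes with truncations.
Hence Remark \ref{r:lim} applies to $A$ and $(A_l)$.

We need the following assertion.

(*) {\it For every $l$ there is a null-homotopy of $[M]$ in $\Phi A_l$ whose image in $\Phi X_{M,l}$ is $s_{M,l}$ and whose image in $\Sigma^{p_i}\Phi X_{N_i,l}$ is $\Sigma^{p_i}s_{N_i,l}$ for each $i$.}

\smallskip
{\it Proof of (*).}
Take models $\cZ_i$ of $N_i$ and maps $\gamma_i\colon\cZ_i\to\t X_{N_i,l}$ as in the definition of $s_{N_i,l}$.
Put
$$D:=\bigvee_iT^{p_i}\wedge\t X_{N_i,l},\qquad E':=\Sing A_l\times_{\Sing B_l}D,\qquad E:=\tau_{\ge0}E'.$$
Lemma \ref{l:model}.b gives a model $\cZ$ of $M$ with maps $\cZ\to T^{p_i}\wedge\cZ_i$, and hence a map $\cZ\to D$.
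By Lemma \ref{l:model}.a, after refining $\cZ$, the map $Z_M\to A_l$ extends to $\cZ$.
So does the homotopy between the two resulting maps $Z_M\to B_l$.
We obtain a map $\cZ\to E'$. It lifts to $E$ because $\cZ$ is connective.

Consider the fibre sequence
$$\Sing(\tau_{<a}F_l)\to E'\to D.$$
By Lemma \ref{l:mod}.ad, each homotopy module of the outer terms lies in some $\cH_h$.
For $0\le q\le n$ the $q$-th one lies in $\cH_{\alpha(n-q)+q-1}$, because

$\bullet$ $\upi_q\Sing(\tau_{<a}F_l)\in\cH_{a-1-q}$, and $a\le\alpha(n-q)+q$;

$\bullet$ $\upi_q(T^{p_i}\wedge\t X_{N_i,l})$ is zero for $q<p_i$, while for $q\ge p_i$ it lies in $\cH_{d(n_i)+2p_i-q}$, and
$$d(n_i)+2p_i-q\le\alpha(n_i)-1+2p_i-q\le\alpha(n-q)+p_i-1\le\alpha(n-q)+q-1.$$

By Lemma \ref{l:mod}.ab, $E$ satisfies the hypothesis of Theorem \ref{t:van}.a.
So $\Psi_nE=0$, and by Lemma \ref{l:std} $[M]$ has a standard null-homotopy in $\Phi E$.
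There are commutative squares from $\cZ\to E$ to $\cZ\to\t X_{M,l}$ and to $T^{p_i}\wedge\gamma_i$.
They preserve standard null-homotopies.
So the image of this null-homotopy in $\Phi A_l$ is as required.

\smallskip
{\it Completion of the proof.}
The null-homotopies as in (*) form an inverse system of non-empty finite sets.
By Remark \ref{r:lim} there is a null-homotopy of $[M]$ in $\Phi A$ which maps to $s_M$ and to every $\Sigma^{p_i}s_{N_i}$.

Put $k:=n-a$.
By Lemma \ref{l:imm}.b this null-homotopy gives an element of $I_k(M)$.
For $n\ge4$ we have $n\ge2\alpha(n)+1$, that is, $2k\ge n+1$.
So by Lemma \ref{l:imm}.a this element comes from an immersion $g\colon M\to\R^{m(n)}$.
The immersion $g$ represents $c(M)$ by the definition of $c(M)$.

Both $g|_{N_i}$ and $c(N_i)$ give elements of $I_{k+p_i}(N_i)$ which lift $\partial_{k+p_i}s_{N_i}$.
Since $m(n)\ge m(n_i+1)$, we have $k+p_i\ge n_i-d(n_i)$.
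So these two elements are equal by Lemma \ref{l:imm}.b.
Hence $[g|_{N_i}]=c(N_i)$ by Lemma \ref{l:imm}.a.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:can}]
Part (b) is Theorem \ref{t:rel} for $r=0$.
Part (a) for diffeomorphisms is proved at the end of \S\ref{s:def}.
In positive codimension it follows from Theorem \ref{t:rel} if $n\ge4$.
If $n\le3$, then $m(n+1)>2\dim N$, so all immersions $N\to\R^{m(n+1)}$ are regularly homotopic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:pair}]
By Theorems \ref{t:rel} and \ref{t:can}.b there is an immersion $M\to\R^{m(n)}$ whose restriction to $N$ is regularly homotopic to an immersion into $\R^{m(j)}$.
Since $m(n)>n$, this regular homotopy extends to $M$ by the covering homotopy theorem for immersions \cite{Hi59}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:group}]
Put $k:=m-n$.
By Lemma \ref{l:imm}.a, $\Imm^m(M)$ is a torsor over the abelian group $\pi_n(S^{k\sigma}\wedge Z_M)_h$, and the listed maps are maps of torsors.
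They preserve the base points by Theorem \ref{t:can}.a.
\end{proof}

\section{Proof of Lemmas \ref{l:imm} and \ref{l:model}}\label{s:top}

Lemma \ref{l:imm} is a restatement of classical results; cf.~\cite{Cr80}.

\begin{proof}[Proof of Lemma \ref{l:imm}]
(a) Put $m:=n+k$.
By Atiyah duality and the fibre sequence defining $\partial_k$, the set $I_k(M)$ is the set of components of the following space.
A point is a stable $G$-map $M^{TM\otimes\sigma}\to S^{m\sigma}$ together with a homotopy from the induced map of geometric fixed points to the projection $M_+\to S^0$.
The differential of an immersion gives such a point.
This defines the required map, and its naturality is clear.

The analogous space with $M_+$ in place of $M^{TM\otimes\sigma}$ is $(k-1)$-connected, hence simply-connected.
The Thom space $M^{TM\otimes\sigma}$ is the cone of $S(TM\otimes\sigma)_+\to M_+$.
So $I_k(M)$ is the set of stable equivariant null-homotopies of the composition
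$$S(TM\otimes\sigma)_+\to S^0\to S^{m\sigma}.$$
The source is a free $G$-complex of dimension $2n-1$, and the map $S^{m-1}\to\Omega^{\infty+1}\Sigma^\infty S^m$ is $(2m-3)$-connected.
So these null-homotopies correspond bijectively to homotopy classes of $G$-maps $S(TM\otimes\sigma)\to S(m\sigma)$.
By \cite{HH62} the map from $\Imm^m(M)$ to the latter set is surjective for $2m\ge3n+1$ and bijective for $2m\ge3n+2$.

(b) The fibre of $\Sigma(S^{k\sigma}\wedge Z_M)_h\to\Sigma(S^{k\sigma}\wedge P)_h$ is $(k+r+1)$-connective.
The obstruction to lifting lies in its $n$-th homotopy group, and two lifts differ by an element of its $(n+1)$-st homotopy group.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:model}]
(a) Let $\cO(M)$ be the ring of real analytic functions on $M$.
By Grauert's theorem $M$ is a Stein compact subset of its complexification.
The ring $\cO(M)\otimes\C$ is the ring of holomorphic germs along $M$.
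It is noetherian by Frisch's theorem, and it is regular \cite[\S1.4]{Be24}.
So by Popescu's theorem \cite{Po86}, $\cO(M)$ is a filtered colimit of smooth $\R$-algebras.

An analytic map $M\to Y(\R)$ is the same as a morphism $\Spec\cO(M)\to Y$.
Analytic vector bundles on $M$ are the same as finitely generated projective $\cO(M)$-modules.
Such modules and their isomorphisms descend to finite stages of the colimit.
Hence the models form a cofiltered category, and $\lim Y=\Spec\cO(M)$.

We have
$$\colim H^*(Y(\C);\Z_2)\overset{(1)}=H^*_{et}(\Spec(\cO(M)\otimes\C);\Z_2)\overset{(2)}=H^*(M;\Z_2),$$
where

$\bullet$ (1) holds by Artin's comparison theorem and because \'etale cohomology commutes with limits of affine schemes;

$\bullet$ (2) is Benoist's comparison theorem \cite{Be24}: for a Stein compact set $K$ the natural map
$\colim_UH^*_{et}(\Spec\cO(U);\Z_2)\to\colim_UH^*(U;\Z_2)$
is bijective, where $U$ runs over the Stein open neighborhoods of $K$.

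The composition is induced by the maps $\varphi$.
The Thom isomorphism and the spectral sequence of the Borel construction now give (a) for $P=\Sigma^iH\Z_2$.
The general case follows by taking extensions.

(b) The ideal of $N$ in $\cO(M)$ is finitely generated, and the quotient by it is $\cO(N)$ by Cartan's Theorem B.
Take a model on which the generators are defined, and let $Y'\subset Y$ be their zero scheme.
Over the finer models we have $\lim Y'=\Spec\cO(N)$.

At each point of $N$ some $p$ of the generators have independent differentials, and they generate the ideal in the local ring of $\cO(M)$.
By compactness, finitely many identities express this at all points of $N$, and they hold on a finer model.
Then $Y'$ is smooth of codimension $p$ along $\varphi(N)$.
The locus where this fails is closed and disjoint from $\varphi(M)$.
Remove it by inverting the sum of the squares of its equations.
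Thus, for a cofinal set of models, $Y'$ is smooth, $\varphi$ is transverse to $Y'(\R)$, and $\varphi^{-1}Y'(\R)=N$.

Let $\nu$ be the normal bundle of $Y'$, and write $\cZ_N=Y_N^{n-p-V_N}$.
After a further refinement $Y'$ maps to $Y_N$, and there is an isomorphism $V|_{Y'}\cong V_N\oplus\nu$ extending a splitting of $TM|_N$ into tangent and normal parts.
Homotopy purity gives a map
$$Y^{n-V}\to(Y')^{n-V+\nu}\to T^p\wedge\cZ_N.$$
The first arrow realizes to the equivariant Pontryagin--Thom collapse.
By transversality its restriction to $Z_M$ is the collapse onto the Thom space of $\nu(\R)|_N$, followed by the inclusion $\nu(\R)\subset\nu(\C)$.
This composition is the Atiyah dual of $N^{TN\otimes\sigma}\to M^{TM\otimes\sigma}$, that is, $e^!$.
\end{proof}

\section{Proof of Lemma \ref{l:psi}}\label{s:psi}

The functors $\Psi_n$ are virtual truncations with respect to a weight structure, in the sense of Bondarko \cite{Bo10}.
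We prove the formal properties that we need.

Let $\cW^+$ be the class of $E\in SH$ such that $[\Sigma^{-s}Y^V,E]=0$ for all Thom objects $Y^V$ and all $s\ge0$.
Let $\cW$ be the class of $A\in SH$ such that $[A,E]=0$ for all $E\in\cW^+$.
Both classes are closed under extensions, sums and smashing with $T^{\pm1}$.
The class $\cW^+$ is closed under $\Sigma$ and filtered colimits, since Thom objects are compact.
The class $\cW$ contains the Thom objects and is closed under $\Sigma^{-1}$ and smash products.
By the Milnor exact sequence, $\cW$ contains the colimit of any sequence $0=A^0\to A^1\to\ldots$ with successive cofibres in $\cW$.

An {\it approximation} of $E$ is a map $A\to E$ with $A\in\cW$ and with cofibre in $\cW^+$.
To construct one, cone off all maps from the spectra $\Sigma^{-s}Y^V$ to $E$, repeat this countably many times, and take the fibre of the map from $E$ to the colimit.

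\smallskip
{\bf Definition of $\Psi_n$.}
Choose approximations $A_0\to E$ and $A_1\to\fib(A_0\to E)$. Define
$$\Psi_nE:=\coker(\pi_n\Phi A_1\to\pi_n\Phi A_0).$$
Every map from an object of $\cW$ to $E$ lifts to $A_0$, and two lifts differ by a map through $A_1$.
So $\Psi_n$ is a well-defined additive functor with a natural map to $\pi_n\Phi$.
It preserves sums, equals $\pi_n\Phi$ on $\cW$, and vanishes on $\cW^+$.
Part (a) is now clear.

\begin{proof}[Proof that $\Psi_n$ is homological]
Let $E'\to E\to E''$ be a fibre sequence.
Take $x\in\pi_n\Phi A_0$ whose image in $\Psi_nE''$ is zero.
Let $A_1''\to A_0''\to E''$ be as in the definition, and put $C:=\cof(A_1''\to A_0'')$.
Then $A_0\to E''$ factors through a map $A_0\to C$ which kills $x$.
Since $\Sigma^{-1}C\in\cW$, we have $A':=\fib(A_0\to C)\in\cW$.
The class $x$ lifts to $\pi_n\Phi A'$, and the map $A'\to E$ lifts to $E'$.
So $x$ comes from $\Psi_nE'$.
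\end{proof}

\begin{proof}[Proof of (c)]
The spectrum $Q_+$ is dualizable with dual $Q^{-TQ}$.
So an approximation $A_0\to Q_+\wedge E$ factors through $Q_+\wedge Q^{-TQ}\wedge A_0$.
This object lies in $\cW$ and is killed by $\Phi$.
\end{proof}

We use the following known facts on the algebraic cobordism spectrum $MGL$.

$\bullet$ The cofibre of the unit map of $MGL$ is built from cells $T^i$, $i>0$, and its smash product with $MGL$ is a sum of spectra $T^i\wedge MGL$. We have $\Phi MGL=MO$.

$\bullet$ $MGL^{p,q}(Y)=0$ for $Y$ smooth and $p>2q$ \cite[Appendix B]{BKWX}.

$\bullet$ $H\simeq MGL/(x_0,x_1,\ldots)$, where $x_0=2$ and $x_i\in\pi_{2i,i}MGL$, $i>0$, are polynomial generators of the Lazard ring (the Hopkins--Morel--Hoyois theorem \cite{Ho15}).

$\bullet$ The Lazard ring maps onto $\pi_*MO$ \cite{Qu69}. So the $x_i$ can be chosen so that $x_{2^b-1}$ maps to zero for every $b\ge0$, and the other $x_i$ map to polynomial generators of $\pi_*MO$ over $\Z_2$.

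Call $E$ {\it pure} if $E\in\cW$ and $\Sigma E\in\cW^+$.
By the first two facts, duality and the Thom isomorphism, $D^V\wedge MGL$ is pure for every smooth projective variety $D$.

\begin{proof}[Proof of (b)]
By (a) it suffices to show that every connective $E$ satisfies $\Psi_n(E\{w\})=0$ for all $n<0$ and $w\in\Z$.
We have
\begin{equation}\label{e:shift}
\Psi_n(\Sigma E\{w\})=\Psi_{n-1}(E\{w-1\}).
\end{equation}
So this property is preserved by colimits and extensions, and it suffices to treat $E=Y_+$.
Compactify $Y$ by a strict normal crossing divisor.
By homotopy purity $Y_+$ is a finite extension of spectra $D^V\{i\}$, where $D$ is smooth and projective and $V$ has rank 0.
So it suffices to treat such a $D^V$.

Let $I$ be the fibre of the unit map of $MGL$.
Then $\Sigma I\in\cW$, and $\Phi I$ is connective.
Put $E_r:=D^V\{w\}\wedge I^{\wedge r}$.
For large $r$ we have $E_r\in\cW$.
The cofibre of $E_{r+1}\to E_r$ is $E_r\wedge MGL$.
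This is a shift of a pure spectrum, so it lies in $\cW$ or in $\cW^+$.
The functor $\Phi$ takes all these spectra to connective ones.
Hence for $n<0$ the functor $\Psi_n$ vanishes on the cofibres and on $E_r$ for large $r$.
So $\Psi_nE_0=0$.
\end{proof}

\begin{proof}[Proof of (d)]
Filter $H=MGL/(x_0,x_1,\ldots)$ by the Koszul degree:
$$L_l=0\quad\text{for}\quad l<0,\qquad L_l/L_{l-1}=\bigvee_{i_1<\ldots<i_l}\Sigma^lT^{i_1+\ldots+i_l}\wedge MGL.$$
The groups $\pi_*\Phi(L_l/L_{l-1})$ form the Koszul complex of $\pi_*MO$ with respect to the images of the $x_i$.
By our choice of the $x_i$, its homology is an exterior algebra over $\Z_2$.
There is one generator for each $b\ge0$, of Koszul degree 1 and total degree $2^b$.
So {\it in total degree $n$ the homology is concentrated in Koszul degree $\alpha(n)$}.

Therefore for $l<\alpha(n)$ every element of $\pi_n\Phi L_l$ is the sum of an element coming from $L_{l-1}$ and an element dying in $L_{l+1}$.
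By induction $\pi_n\Phi L_w\to\pi_n\Phi L_{w+1}$ is zero for $w<\alpha(n)$.

The spectra $\Sigma^{-l}(L_l/L_{l-1})$ are pure, and $\Gm=\Sigma^{-1}T$.
So $L_w\{w\}\to H\{w\}$ is an approximation.
The fibre of $L_w\{w\}\to L_{w+1}\{w\}$ lies in $\cW$, and its map to $H\{w\}$ is zero.
We have just seen that it surjects onto $\pi_n\Phi(L_w\{w\})$.
Hence $\Psi_n(H\{w\})=0$.
\end{proof}

\section{Proof of Lemma \ref{l:mod}}\label{s:mod}

Let $K$ be the homotopy module of Milnor $K$-theory mod 2, and $\rho\colon K\to K\{1\}$ multiplication by the symbol of $-1$.
For an integer $c\ge1$ put
$$K_c:=\ker(\rho^c\colon K\to K\{c\}),\quad K^c:=\coker(\rho^c\colon K\{-c\}\to K),\quad R_c:=K/K_c.$$
Let $Q_c$ be the real projective quadric defined by a sum of $2^{c-1}+1$ squares.
This is the norm quadric of the symbol $\rho^c$.
Put $K_\infty=K^\infty:=K$, $Q_\infty:=\Spec\R$ and $\rho^\infty:=0$.
Denote $\Lambda:=\Z_2[\rho]=K_*(\R)$.

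We use the following known facts. Here $F$ is a finitely generated field over $\R$, and $c<\infty$.

\smallskip
(A) The sheaf $K_q$ is the sheafification of $H^q_{et}(-;\Z_2)$, and there is a cofibre sequence $\Sigma H\{-1\}\to H\to K$ \cite{Vo03}, \cite[\S2]{OVV}.

\smallskip
(B) The following sequence is exact, where $x$ runs over the closed points of $(Q_c)_F$ and the first map is the transfer \cite[Theorem 2.1]{OVV}:
$$\bigoplus_xK_*(F(x))\to K_*(F)\xrightarrow{~\rho^c~}K_{*+c}(F)\to K_{*+c}(F(Q_c)).$$

(C) $H^0(Q_c,K_*)=\Lambda/\rho^c$.

This is clear for $c=1$ and in degree 0.
For $c>1$ the quadric $Q_c$ is stably birational to a Pfister quadric.
By \cite{KS00} the degree $q$ unramified cohomology of a Pfister quadric with coefficients $\Q/\Z(q-1)$ comes from the ground field.
The map from cohomology with coefficients $\Z_2$ to cohomology with these coefficients is injective for every field by \cite{Vo03}.
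For the field $\R$ and $q>0$ it is bijective.
So $\Lambda$ maps onto $H^0(Q_c,K_*)$, and the kernel is given by (B).

\smallskip
(D) Let $\check C$ be the \v Cech nerve of $Q_c$, and $E_c:=\cof(\check C_+\wedge H\to H)$.
Then $\pi_{**}E_c$ over $F$ is a free $R_c(F)$-module with basis
$$r_0^{\varepsilon_0}\cdots r_{c-2}^{\varepsilon_{c-2}}r_{c-1}^l,\qquad\varepsilon_i\in\{0,1\},\quad l\ge0.$$
Here $r_i$ has bidegree $(2^{i+1}-1,2^i-1)$, which is that of the sphere $T^{2^i}\{-1\}$.
The $i$-th Milnor operation sends $r_i$ to 1, so the basis is compatible with field extensions.
See \cite[Theorem 3.5 and Corollary 3.6]{Vi22}.
(If $\rho^c=0$ in $K_*(F)$, then $Q_c$ has an $F$-point, and both $\pi_{**}E_c$ and $R_c(F)$ are zero.)

\smallskip
Call $E\in SH$ {\it small} if $\Psi_n(E\{w\})=0$ whenever $w<\alpha(n)$.
Small spectra are closed under extensions and under the twist $\{-1\}$.
By (\ref{e:shift}) and the inequality $\alpha(n)\le\alpha(n-1)+1$ they are closed under $\Sigma$, and hence under cofibres.
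The spectrum $H$ is small by Lemma \ref{l:psi}.d.

\begin{Lemma}\label{l:small}
The homotopy module $K_c$ is small for $1\le c\le\infty$.
\end{Lemma}

\begin{proof}
For $c=\infty$ this follows from (A). Let $c<\infty$.
By Lemma \ref{l:psi}.c all the functors $\Psi_n$ vanish on all twists of $\check C_+\wedge H$.
So $E_c$ is small.

Every $q\ge0$ has a unique expression $q=\sum_{i\le c-2}\varepsilon_i2^i+l2^{c-1}$.
Put $w(q):=\sum\varepsilon_i+l$. Then $w(q)\ge\alpha(q)$.
Isomorphisms of homotopy modules are detected on fields.
So by (D), multiplication by the corresponding basis element gives
$$\Sigma^q\upi_qE_c\cong T^q\wedge R_c\{-w(q)\}.$$

We prove by induction on $n$ that for all $w<\alpha(n)$
$$\Psi_n\bigl((\tau_{\ge1}E_c)\{w\}\bigr)=0\quad\text{and}\quad\Psi_n(R_c\{w\})=0.$$
For $n<0$ this holds by Lemma \ref{l:psi}.b.
Let $n\ge0$.
For the first equality it suffices to consider the layers in degrees $1\le q\le n$.
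They contribute the groups $\Psi_{n-q}(R_c\{w-w(q)\})$.
These vanish by induction, because
$$w-w(q)<\alpha(n)-\alpha(q)\le\alpha(n-q).$$
The second equality follows by induction from the exact sequence
$$\Psi_n(E_c\{w\})\to\Psi_n(R_c\{w\})\to\Psi_{n-1}\bigl((\tau_{\ge1}E_c)\{w-1\}\bigr).$$

Thus $\tau_{\ge1}E_c$ is small.
The spectrum $H_c:=\fib(H\to R_c)$ is an extension of $\tau_{\ge1}E_c$ by $\check C_+\wedge H$, so it is small.
By (A), $K_c$ is the cofibre of a map $\Sigma H\{-1\}\to H_c$, so it is small too.
\end{proof}

{\bf Definition of $\cF$, $\ev$ and $\cH_h$.}
Let $\cF$ be the category of finitely presented additive functors from finitely generated graded $\Lambda$-modules to abelian groups.
This is the free abelian category on a graded $\Lambda$-module.
It has enough projectives, which are the functors $\Hom(L,-)$, and enough injectives, which are the functors $(L\otimes_\Lambda-)_0$; see \cite[Chapters 10 and 12]{Pr09}.
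Each $L$ is a sum of shifts of the modules $\Lambda/\rho^c$, $1\le c\le\infty$.
Denote by $\mathsf K_c$ and $\mathsf K^c$ the projective and the injective object corresponding to $\Lambda/\rho^c$.

The action of $\rho$ on the twists of $K$ defines an exact functor $\ev$ from $\cF$ to homotopy modules.
It satisfies $\ev\mathsf K_c=K_c$ and $\ev\mathsf K^c=K^c$.
It takes the shift of grading to the twist, and we write $\{w\}$ for both.

Let $\cH_h$ be the class of finite extensions of homotopy modules $\ev\mathsf J$, where $\mathsf J$ is a subquotient in $\cF$ of $\mathsf K_\infty\{w\}$ for some $w\le h$.
Then Lemma \ref{l:mod}.a is clear.

\begin{Lemma}\label{l:full}
The functor $\ev$ is fully faithful.
\end{Lemma}

\begin{proof}
Take a projective presentation of the source and an injective copresentation of the target.
Since $\ev$ is exact, it suffices to compare the maps $\mathsf K_c\to\mathsf K^{c'}\{w\}$ with the maps $K_c\to K^{c'}\{w\}$.
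Summed over $w$, the former make up the group $\Lambda/\rho^{\min(c,c')}$ by the Yoneda lemma.

Since $\rho^c$ vanishes in the function field of $Q_c$, we have a section $1\in H^0(Q_c,K_c)$.
Maps of homotopy modules commute with restrictions, transfers and multiplication by units.
So by (B) a map from $K_c$ is determined by its value on this section.
It remains to show that the natural map
$$\Lambda/\rho^{\min(c,c')}\to H^0(Q_c,K^{c'}_*)$$
is bijective.

If $c\le c'$, then $K^{c'}=K$ on $Q_c$, and we apply (C).
Let $c>c'$.
By (B) applied to the function field of $Q_c$, the pullback
$$H^0(Q_c,K^{c'}_*)\to H^0(Q_c\times Q_{c'},K^{c'}_*)=H^0(Q_c\times Q_{c'},K_*)$$
is injective.
The variety $Q_c$ is rational over the function field of $Q_{c'}$.
So by stable birational invariance and (C) the last group is $\Lambda/\rho^{c'}$.
The composition from $\Lambda/\rho^{c'}$ is the identity, which proves the assertion.
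\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mod}.b]
Let $u\colon J\to J'$ be the given map.
First assume that $J=\ev\mathsf J$.
We show by induction on the number of layers of $J'$ that $\ker u$ is the image under $\ev$ of a subobject of $\mathsf J$, and that $\coker u\in\cH_{h'}$.

Write $0\to J''\to J'\to\ev\mathsf J'\to0$, where $\ev\mathsf J'$ is the last layer.
By Lemma \ref{l:full} the composition $J\to\ev\mathsf J'$ is $\ev\mathsf v$ for some map $\mathsf v$ in $\cF$.
So $u$ restricts to a map $u_1\colon\ev\ker\mathsf v\to J''$, to which the inductive hypothesis applies.
We have $\ker u=\ker u_1$ and an exact sequence
$$0\to\coker u_1\to\coker u\to\ev\coker\mathsf v\to0.$$
This completes the inductive step.

In general use induction on the number of layers of $J$.
Let $u_0$ be the restriction of $u$ to the first layer $J_0\subset J$, and $\overline u\colon J/J_0\to\coker u_0$ the induced map.
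Then $\coker u=\coker\overline u$, and $\ker u$ is an extension of $\ker\overline u$ by $\ker u_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mod}.c]
We must show that $\ev\mathsf J$ is small for every subquotient $\mathsf J$ of $\mathsf K_\infty$.
Small spectra are closed under cofibres, so we may assume that $\mathsf J\subset\mathsf K_\infty$.

A non-zero map $\mathsf K_c\{w\}\to\mathsf K_{c'}\{w'\}$ is multiplication by $\rho^{w'-w}$, so it exists only for $w\le w'$.
Hence there is an epimorphism $\mathsf P_0\to\mathsf J$, where $\mathsf P_0$ is a finite sum of objects $\mathsf K_c\{w\}$ with $w\le0$.
Its kernel $\mathsf P_1$ is the kernel of the map $\mathsf P_0\to\mathsf K_\infty$ between representable functors.
So $\mathsf P_1$ is representable.
Since it embeds in $\mathsf P_0$, it is also a finite sum of objects $\mathsf K_c\{w\}$ with $w\le0$.
By Lemma \ref{l:small} both $\ev\mathsf P_1$ and $\ev\mathsf P_0$ are small.
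So their cofibre $\ev\mathsf J$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mod}.d]
The spectrum $\Sing H\Z_2$ represents the Borel cohomology of $Y(\C)$.
This equals $H^*_{et}(Y;\Z_2)$ \cite{Cx79}.
The Thom isomorphism gives an equivalence $S^\sigma\wedge H\Z_2\simeq\Sigma H\Z_2$ of Borel spectra.
So by (A) the unit map induces an isomorphism $K\cong\upi_0\Sing H\Z_2$, and
$$\upi_q\Sing\Sigma^iH\Z_2\cong K\{i-q\}\in\cH_{i-q}.$$
The spectrum $P$ is a finite extension of spectra $\Sigma^iH\Z_2$ with $i\le j$, and $\Sing$ is exact.
So (d) follows from (a), (b) and the long exact sequence of homotopy modules.
\end{proof}

\section{Discussion of the method}\label{s:disc}

\begin{Remark}[Idea of the proof]\label{r:idea}
The obstruction to immersing $M$ lives in the Thom spectrum of the {\it complexified} normal bundle, with complex conjugation as the involution.
This is the structure carried by the complex points of a real variety with an algebraic vector bundle.
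By Lemma \ref{l:model}, every Postnikov stage of the problem with finite coefficients extends to such a variety.

Smooth varieties have two properties which are preserved by extensions: they lie in $\cW$, and they are connective.
By the first, the fundamental class lies in $\Psi_n$.
By the second, a cohomology class of degree $i$ lifts to $H\{i\}$.
Together they force the class into Koszul degrees at most $i$, while a Tate class of degree $n$ needs Koszul degree $\alpha(n)$.
This accounts for the primary obstructions.

Since $\Psi_n$ is homological, the higher obstructions can be treated in the same way.
The difficulty is that the functor $P\mapsto\t P$ is not exact.
It is overcome in \S\ref{s:mod}: the kernels which arise are built from the modules $\ker\rho^c$, and these are governed by quadrics without real points.
\end{Remark}

\begin{Remark}[What is not proved]\label{r:emb}
The {\it embedding conjecture} says that every $n$-manifold embeds in $\R^{m(n)+1}$. We do not prove it.
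The obstruction to embedding involves the bundle $TM\times TM$ over $M\times M$ with the involution exchanging the factors.
Away from the diagonal this bundle need not have a complex structure on which the involution acts antilinearly.
So Lemma \ref{l:model} does not apply.
The argument also uses the tangent vector bundle, so it does not cover PL or topological manifolds.
\end{Remark}

\begin{Problem}
(a) For even $n$ we have $m(n+1)=m(n)+1$, so $c(M)$ lies in the dimension of the embedding conjecture. Compute the bordism class of the double point manifold of $c(M)$.

(b) For which $n$ does every $n$-manifold have a diffeomorphism-invariant class in $\Imm^{m(n+1)-1}(M)$? Example \ref{e:sharp}.b excludes $n=2$.
\end{Problem}

\end{document}
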